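# Normal Numbers with Discrepancy Below Levin's Bound

Claude

*Autonomous unpublished manuscript*

**Abstract**

Korobov asked in 1955 how evenly the fractional parts of $\xi, p\xi, p^2\xi, \ldots$ can be distributed. In 1999 Levin constructed a number $\xi$ for which the first $N$ of them have discrepancy $O(\log^2 N)$, and it has been suggested that this order is optimal. We show that it is not. For every prime base $p$ there is a number with discrepancy $O(\log^{15/8} N)$. The proof writes the discrepancy as a sum of errors of many two-dimensional latin square colorings, of the kind used for declustering, and chooses the colorings so that these errors cancel.

## 1 Introduction

A real number $\xi$ is normal to base $p$ if every block of digits occurs in its expansion with the expected frequency. Equivalently, the fractional parts $\{p^n\xi\}$ are uniformly distributed in $[0,1)$. The speed of convergence is measured by the discrepancy, the largest deviation of the number of points in an interval from its expected value. For almost all $\xi$, the first $N$ points have discrepancy roughly $\sqrt N$ [Phi75].

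Korobov [Kor55] asked for the smallest discrepancy that a normal number can have; see Bugeaud [Bug12] for the history. By Schmidt's theorem [Sch72], no sequence has discrepancy $o(\log N)$. General sequences attain the order $\log N$, but the known examples choose each point freely. In our problem, consecutive points share all their digits but one.

Levin [Lev99] achieved $O(\log^2 N)$. He concatenates blocks that are obtained by applying a Pascal matrix to the digits of a counter. Each of the roughly $\log N$ positions within a block then yields a sequence of discrepancy $O(\log N)$, and these errors are added up. Becher and Carton [BC19] extended the construction to nested perfect necklaces, with the same bound.

Hofer and Larcher [HL23a, HL23b] proved that the order $\log^2 N$ is exact for Levin's number, first in base $2$ and then in all prime bases. They pointed out that this might support the guess that no normal number does better. As far as we know, Levin's bound has not been improved.

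**Our Results:** We refute this guess in every prime base by giving a number with discrepancy $O(\log^{15/8} N)$. We do not determine the optimal order.

We keep Levin's linear blocks and his use of the Pascal matrix, but work modulo a large power $q$ of $p$. One step of the analysis resembles an idea of Doerr, Hebbinghaus and Werth [DHW06] from the declustering problem. They shift one low-discrepancy point set to obtain a coloring in which every row contains every color once. Complete rows then cause no error, so a query to a large grid reduces to a query to a single period.

We make a similar reduction on each scale of the counter and at each position of the block. What remains is a large family of queries to $q\times q$ latin squares. Each square is described by one multiplier, and we can choose the multipliers almost independently. The main work is to show that the queries have very small mean even after all multipliers with large errors have been excluded.

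## 2 Discrepancy Theory

In this section we introduce the two notions of discrepancy that we need and state our results. Throughout, $p$ is a fixed prime and implicit constants depend only on $p$. We write $e(z)=\exp(2\pi \mathrm{i} z)$, $v$ for the $p$-adic valuation, and $\tau$ for the number of divisors.

### 2.1 Geometric Discrepancy

For $\xi\in\mathbb R$ let

$$D_N(\xi):=\sup_{0\le\alpha\le1}\Big|\,|\{0\le n<N : \{p^n\xi\}<\alpha\}|-N\alpha\,\Big|.$$

Admitting all intervals changes this quantity by a factor of at most two. The number $\xi$ is normal to base $p$ if and only if $D_N(\xi)=o(N)$.

**Theorem 1.** *For every prime $p$ there is a real number $\xi$ with $D_N(\xi)=O(\log^{15/8}N)$ for all $N\ge2$.*

### 2.2 Combinatorial Discrepancy

Let $s$ be a sufficiently large integer, $q:=p^s$, $\mathbb Z_q:=\mathbb Z/q\mathbb Z$, and

$$G:=\{a\in\mathbb Z_q : a\equiv1 \pmod p\}.$$

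For a *multiplier* $a\in G$, give $(t,w)\in\mathbb Z\times\mathbb Z_q$ the color $w-at$. This is a cyclic declustering scheme [PAAE98]. It is a latin square coloring whose color classes are the shifts of the lattice point set $\{(t,at)\}$.

Let $1\le r\le s$ and $Q=p^r$. A *query of order $r$* consists of an integer $t_0$, an interval $J$ of integers, and a cyclic interval $I\subseteq\mathbb Z_q$ whose length is a multiple of $q/Q$. Its *error* is the function

$$F(a):=\Big|\Big\{u\in J : a\big(t_0+\tfrac qQ u\big)\in I\Big\}\Big|-\frac{|J|\,|I|}{q}.$$

A *batch* is a sum of errors that contains at most two queries of each order.

**Theorem 2.** *There is a set $G^*\subseteq G$ with $|G\setminus G^*|=O(s^{-3}|G|)$ such that, for every batch $\Phi$ and for $a$ uniformly distributed in $G^*$,*

(i) $|\Phi(a)|=O(s^6)$,

(ii) $\mathbb E\,\Phi(a)^2=O(s^8)$,

(iii) $|\mathbb E\,\Phi(a)|=O(s)$.

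Part (iii) is the source of our improvement. A single query spans up to $s$ scales, but the mean error per query in a full batch is only constant.

## 3 The Multipliers

Here is an outline of the proof of Theorem 2. Large errors occur when $a$ is congruent to a fraction with small numerator and denominator; this is familiar from the theory of good lattice points [Nie92]. We exclude such multipliers. The Fourier terms belonging to all other fractions have small mean over the whole of $G$. The exclusion hardly changes this mean, because two different fractions are seldom close to the same multiplier.

The last point uses the following special case of a theorem of Shiu [Shi80].

**Theorem 3 (Shiu).** *If $z\ge2$, $z^{1/6}\le w\le z$, $k\le w^{5/6}$ and $\gcd(c,k)=1$, then*

$$\sum_{\substack{z-w<n\le z\\ n\equiv c \ (\mathrm{mod}\ k)}}\tau(n)^2=O\Big(\frac{w}{\varphi(k)}\log^3 z\Big),$$

*where $\varphi$ is Euler's function.*

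Let $\mathcal F$ be the set of reduced fractions $f=h'/h$ with $0<|h|,|h'|\le q$ and $h\equiv h' \pmod p$. Note that $h$ and $h'$ are prime to $p$. For $a\in G$ define the *depth* and the *weight* of $f$ by

$$\rho_f:=\min\{s,\ v(ah-h')\},\qquad \eta_f:=\frac{p^{\rho_f}}{|hh'|}.$$

For $1\le\rho\le s$, the condition $\rho_f\ge\rho$ describes one residue class of $a$ modulo $p^\rho$. It has probability $p^{1-\rho}$ if $a$ is uniform in $G$.

Put $T:=s^6$ and $\bar\eta_f:=\min\{\eta_f,T\}$. We call $f$ *heavy* if $\eta_f>T$, and *light* otherwise.

**Lemma 4.** *For $a$ uniform in $G$,*

$$\sum_f\mathbb E\,\bar\eta_f=O(s^3),\qquad \sum_f\mathbb E\,\bar\eta_f^2=O(s^8),\qquad \sum_{f\ne g}\mathbb E\,\bar\eta_f\bar\eta_g=O(s^7).$$

*Proof.* Each value $n\le q^2$ of $|hh'|$ is taken by $O(\tau(n))$ fractions. Hence the first sum is $O(s\sum_{n\le q^2}\tau(n)/n)=O(s^3)$. The second is at most a constant times

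$$\sum_{\rho=1}^s p^{-\rho}\sum_{n\le q^2}\tau(n)\min\{p^\rho/n,\,T\}^2=\sum_{\rho=1}^sO(sT)=O(s^8).$$

For the third sum, let $f=h_1'/h_1$ and $g=h_2'/h_2$ be different fractions. By symmetry it suffices to consider prescribed depths $\rho_f=\rho\le\rho'=\rho_g$. This event has probability at most $p^{1-\rho'}$. It is empty unless $Q:=p^\rho$ divides the non-zero number $h_1h_2'-h_2h_1'$.

Let $n\le n'$ be the two numbers $|h_1h_2'|$ and $|h_2h_1'|$. They are prime to $p$, and $n'+n$ or $n'-n$ is a positive multiple of $Q$. Each such pair $(n,n')$ comes from $O(\tau(n)\tau(n'))$ pairs of fractions.

Fix powers of two $X\le X'$. Let $\Sigma$ be the sum of $\tau(n)\tau(n')$ over all such pairs with $X/2<n\le X$ and $X'/2<n'\le X'$. We may assume $X'\ge Q/2$, so each $n$ has $O(X'/Q)$ partners. Since $\bar\eta_f\bar\eta_g\le\min\{T^2,p^{\rho+\rho'}/(nn')\}$, the choice $(\rho,\rho',X,X')$ contributes at most a constant times

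$$\Sigma\cdot\min\Big\{\frac{T^2}{Q},\frac{Q}{XX'}\Big\}. \tag{1}$$

There are $O(s^4)$ choices, so it suffices to show that (1) is $O(s^3)$.

Suppose first that $X'\ge Q^{5/4}$ or $X\ge Q^{1/4}$. We use $\tau(n)\tau(n')\le\tau(n)^2+\tau(n')^2$ and show that $\Sigma=O(s^3XX'/Q)$. For the terms $\tau(n)^2$ this follows from Theorem 3 and the bound on the number of partners. For the terms $\tau(n')^2$ there are two cases.

- If $X'\ge Q^{5/4}$, fix $n$ and apply Theorem 3 to the classes $n'\equiv\pm n \pmod Q$.
- Otherwise $X\ge Q^{1/4}>X'^{1/5}$. Write $n'=kQ\pm n$ with $1\le k\le 2X'/Q$. For fixed $k$ and fixed sign, $n'$ lies in an interval of length at most $X$. Theorem 3 with modulus one bounds the sum over this interval by $O(s^3X)$.

In the remaining case we have $XX'\le Q^{3/2}$. The divisor bound $\tau(n)=O(n^{1/18})$ gives $\Sigma=O(Q^{1/12}XX'/Q)$. Thus (1) is at most a constant times

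$$Q^{1/12}\min\{T^2Q^{-1/2},1\}\le T^{1/3}=s^2. \qquad\square$$

We also need a bound for double sine sums. Bounds of this type are classical, and we include the short proof.

**Lemma 5.** *Let $w,w'$ be non-increasing functions on the positive integers with $0\le w(h),w'(h)\le1/h$. Then, uniformly in the real numbers $\phi,\theta$ and $X>0$,*

$$\sum_{hh'\le X}w(h)w'(h')\sin(h\phi)\sin(h'\theta)=O(1).$$

*Proof.* We may assume $0<\theta\le\pi$. Let $S(H):=\sum_{h'\le H}w'(h')\sin(h'\theta)$. Then $|S(H)|\le H\theta$, and partial summation gives $|S(\infty)-S(H)|=O(1/(H\theta))$. In particular, $S$ is uniformly bounded, and

$$S(X/h)=S(\infty)\,\mathbf 1[h\le X\theta]+O\Big(\min\Big\{\frac{X\theta}{h},\frac{h}{X\theta}\Big\}\Big).$$

Multiply by $w(h)\sin(h\phi)$ and sum over $h$. The error terms add up to $O(1)$. The main term is $S(\infty)\sum_{h\le X\theta}w(h)\sin(h\phi)$, and this sum is bounded for the same reason as $S$. $\square$

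*Proof of Theorem 2.* We first expand the error of a query of order $r$, with $Q=p^r$. For $0<|x|\le q/2$ and $0<|y|\le Q/2$ put

$$c(x):=\frac1q\sum_{w\in I}e\Big(-\frac{xw}q\Big),\qquad d(y):=e\Big(\frac{yt_0}q\Big)\sum_{u\in J}e\Big(\frac{yu}Q\Big).$$

Summing the geometric series gives

$$c(x)=\frac{e(x\phi_1)-e(x\phi_2)}{2\mathrm i\,q\sin(\pi x/q)},\qquad d(y)=\frac{e(y\theta_1)-e(y\theta_2)}{2\mathrm i\sin(\pi y/Q)} \tag{2}$$

with real numbers $\phi_1,\phi_2,\theta_1,\theta_2$ that depend only on the query. In particular, $|c(x)|\le1/(2|x|)$ and $|d(y)|\le Q/(2|y|)$.

Since $q/Q$ divides $|I|$, we have $c(x)=0$ whenever $Q$ divides $x$. Fourier inversion on $\mathbb Z_q$ therefore yields

$$F(a)=\sum_{\substack{0<|x|<q/2,\ 0<|y|<Q/2\\ ax\equiv y\ (\mathrm{mod}\ Q)}}c(x)\,d(y)\,e\Big(\frac{(ax-y)t_0}{q}\Big)+O\Big(\frac sQ\Big). \tag{3}$$

The error term accounts for the frequencies with $ax\equiv Q/2 \pmod Q$, which exist only for $p=2$. From now on we set $c(x):=0$ for $|x|\ge q/2$ and $d(y):=0$ for $|y|\ge Q/2$.

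Write $(x,y)=\lambda(h,h')$ with $\lambda=\gcd(x,y)>0$. If this pair occurs in (3), then $v(x)=v(y)=v(\lambda)<r$, and $f=h'/h$ belongs to $\mathcal F$. Conversely, a pair of this form in the stated range occurs if and only if $\rho_f+v(\lambda)\ge r$. The terms belonging to $f$ thus have total absolute value at most

$$\sum_{\lambda:\ v(\lambda)\ge r-\rho_f}\frac{Q}{\lambda^2|hh'|}=O\big(\eta_f\,p^{-|r-\rho_f|}\big).$$

Summing over the queries of a batch, we obtain

$$\Phi(a)=\sum_{f\in\mathcal F}\Phi_f(a)+O(s),\qquad |\Phi_f(a)|=O(\eta_f). \tag{4}$$

Let $G^*$ consist of all $a\in G$ for which no fraction is heavy and $\sum_f\bar\eta_f\le2T$. Outside $G^*$ we have $\sum_f\bar\eta_f\ge T$. By Markov's inequality and Lemma 4, this happens with probability $O(s^{-3})$. Parts (i) and (ii) now follow from (4) and Lemma 4.

For part (iii), let $\Phi^\flat$ be the sum of $\Phi_f$ over all light fractions. On $G^*$ we have $\Phi=\Phi^\flat+O(s)$. Outside $G^*$ we have

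$$T\sum_{f\text{ light}}\eta_f\le\sum_{f\ne g}\bar\eta_f\bar\eta_g.$$

Indeed, this is clear if some $g$ is heavy. Otherwise all weights are at most $T$ and their sum exceeds $2T$, so that $\sum_{g\neq f}\bar\eta_g\ge T$ for every $f$. By Lemma 4, the multipliers outside $G^*$ contribute $O(s^7/T)=O(s)$ to the mean of $\Phi^\flat$ over $G$. A batch has at most $2s$ queries, so it remains to prove the following.

**Claim.** *For $a$ uniform in $G$, the sum of the terms in (3) that belong to light fractions has expectation $O(1)$.*

Fix $\lambda$ with $v(\lambda)<r$, and put $\rho_1:=r-v(\lambda)$. Let $\rho_2(n)$ be the least integer $\rho\ge\rho_1$ with $p^\rho>Tn$. The pair $(x,y)=\lambda(h,h')$ occurs with a light fraction exactly if $\rho_1\le\rho_f<\rho_2(|hh'|)$.

Given $\rho_f\ge\rho$, the residue $ah-h'$ is uniform among the multiples of $p^\rho$ in $\mathbb Z_q$. Hence

$$\mathbb E\Big[\mathbf 1[\rho_f\ge\rho]\;e\Big(\frac{(ax-y)t_0}q\Big)\Big]=\omega(\rho),$$

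where $\omega(\rho):=p^{1-\rho}$ if $\rho\le s$ and $q\mid\lambda t_0p^\rho$, and $\omega(\rho):=0$ otherwise. The contribution of $\lambda$ to the expectation is therefore

$$\sum_{h,h'}\big(\omega(\rho_1)-\omega(\rho_2(|hh'|))\big)\,c(\lambda h)\,d(\lambda h'), \tag{5}$$

summed over coprime non-zero integers $h\equiv h'\pmod p$ of both signs.

The function $\rho_2$ is non-decreasing. So the first factor in (5), as a function of $|hh'|$, has maximum modulus and total variation $O(p^{-\rho_1})=O(p^{v(\lambda)}/Q)$. By partial summation, (5) is at most this quantity times

$$\sup_X\Big|\sum_{|hh'|\le X}c(\lambda h)\,d(\lambda h')\Big|, \tag{6}$$

with the same restrictions on $h$ and $h'$.

We remove the coprimality condition by Möbius inversion. This replaces $\lambda$ by $\Lambda=\lambda k$ and $X$ by $X/k^2$, where $p\nmid k$. The remaining condition $h\equiv h'\not\equiv0\pmod p$ is a linear combination of the $p^2$ additive characters of $(h,h')$ modulo $p$, with bounded coefficients. Each character only changes the phases in (2).

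Now combine $h$ with $-h$ and $h'$ with $-h'$. For each $k$ we obtain $O(1)$ sums as in Lemma 5, each multiplied by $O(Q/\Lambda^2)$. Their weights are

$$w(h)=\frac{\Lambda\,\mathbf 1[\Lambda h<q/2]}{q\sin(\pi\Lambda h/q)},\qquad w'(h')=\frac{\Lambda\,\mathbf 1[\Lambda h'<Q/2]}{Q\sin(\pi\Lambda h'/Q)},$$

which satisfy the assumptions of that lemma. Hence (6) is $O(\sum_kQ/(\lambda k)^2)=O(Q/\lambda^2)$, and (5) is $O(p^{v(\lambda)}/\lambda^2)$. The sum of these bounds over all $\lambda$ converges. This proves the claim and the theorem. $\square$

## 4 The Upper Bound

In this section we construct the digits of $\xi$. We define a finite word from a matrix, express its discrepancy through batches in Lemma 6, and show how to choose the matrix in Lemma 7.

Let $M:=s^7$, and let $L$ be the power of $p$ with $16M\le L<16pM$. Consider matrices $A=(A_{j,k})$ over $\mathbb Z_q$ with $0\le j<L$ and $0\le k<M$. Row indices are read modulo $L$. We call $A$ *admissible* if, for $0\le j<L$,

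$$A_{j,k}\equiv\binom jk \pmod p,\qquad\text{and}\qquad A_{j,k}=0\ \text{ whenever } j<k.$$

For $k<M$, the residues $\binom jk \bmod p$ have period $L$ in $j$. Moreover, $\det\big(\binom{j+i}{l}\big)_{0\le i,l<k}=1$. So the minor $\Delta_{j,k}$ of $A$ formed by the rows $j,\ldots,j+k-1$ and the columns $0,\ldots,k-1$ is congruent to $1$ modulo $p$ for all $j$ and all $k\le M$.

Consequently, for all $j$ and $k<M$ there are unique coefficients $\mu_0,\ldots,\mu_{k-1}\in\mathbb Z_q$ with

$$A_{j+k,l}=\sum_{i<k}\mu_iA_{j+i,l}\qquad\text{for all }l<k.$$

They depend only on $j$, $k$ and the first $k$ columns. For $k\ge1$, the coefficient $\mu_0=\pm\Delta_{j+1,k}/\Delta_{j,k}$ is a unit. The *multipliers* of $A$ are

$$a_{j,k}:=A_{j+k,k}-\sum_{i<k}\mu_iA_{j+i,k}=\frac{\Delta_{j,k+1}}{\Delta_{j,k}}\in G. \tag{7}$$

For $0\le n<q^M$ write $n=\sum_kn_kq^k$ with $0\le n_k<q$. Define the *block* $B(n):=A\,(n_0,\ldots,n_{M-1})^{\mathsf T}$. It consists of $L$ *symbols* from $\mathbb Z_q$. We write each symbol with $s$ digits in base $p$, the most significant one first. Finally, let

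$$W(A):=B(0)\,B(1)\cdots B(q^M-1).$$

**Lemma 6.** *Let $A$ be admissible, and consider an infinite digit string that begins with $W(A)$. Let $0\le N<q^M$ and $\alpha\in[0,1)$. Let $Z$ count those of the first $NLs$ positions at which the remaining string is lexicographically smaller than the expansion of $\alpha$. Then*

$$Z-NLs\alpha=\sum_{k<M}\sum_{j<L}\Phi_{j,k}(a_{j,k})+O(LMs).$$

*Here $\Phi_{j,k}$ is a batch. It is given by a rule that uses only*

- *the data $N$, $y=B(N)$ and the first $Ms$ digits of $\alpha$,*
- *the columns $0,\ldots,k-1$ of $A$, and*
- *the multiplier $a_{j-1,k}$.*

*The rule is defined for every $y\in\mathbb Z_q^L$.*

*Proof.* We split the counter values $n<N$ into cells in which every digit string of a certain length occurs exactly once. Only one point of each cell then contributes to the error, and its next digits are read off a latin square.

For $k<M$ and $1\le t\le N_k$, the *cell* $(k,t)$ consists of the $q^k$ numbers $n$ with $n_k=N_k-t$ and $n_l=N_l$ for all $l>k$. These cells partition $\{0,\ldots,N-1\}$.

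For $n$ in this cell, let $x_0,x_1,\ldots$ be the symbols of $B(n)B(n+1)$. Let $\tilde x_0,\tilde x_1,\ldots$ be those of $B(n)B(n)$. Since $\Delta_{j,k}$ is a unit, the map $n\mapsto(\tilde x_j,\ldots,\tilde x_{j+k-1})$ is a bijection from the cell to $\mathbb Z_q^k$. By (7),

$$\tilde x_{j+k}-y_{j+k}=\sum_{i<k}\mu_i(\tilde x_{j+i}-y_{j+i})-a_{j,k}\,t. \tag{8}$$

We next pass from $\tilde x$ to $x$. The two agree at all indices below $L$. Suppose that exactly the $\kappa$ lowest base $q$ digits of $n$ equal $q-1$. Passing to $n+1$ adds one modulo $q$ to each of $n_0,\ldots,n_\kappa$. Hence, for $l<M$,

$$x_{L+l}-\tilde x_{L+l}=\sum_{i\le\min\{\kappa,l\}}A_{l,i}.$$

The number $\min\{\kappa,l\}$ is determined by $n_0,\ldots,n_{l-1}$. The first $M$ rows of $A$ form a triangular matrix with units on the diagonal. By induction on $l$, these digits are therefore determined by $x_L,\ldots,x_{L+l-1}$ and the first $l$ columns. So $x$ arises from $\tilde x$ by a triangular change of variables.

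It follows that $n\mapsto(x_j,\ldots,x_{j+k-1})$ is also a bijection from the cell to $\mathbb Z_q^k$ for $0\le j\le L$. Equation (8) turns into

$$x_{j+k}=\psi-a_{j,k}(t-\epsilon). \tag{9}$$

Here $\psi\in\mathbb Z_q$ and $\epsilon\in\{0,1\}$ depend only on $x_j,\ldots,x_{j+k-1}$, on $y$ and on the first $k$ columns. The term $\epsilon$ is needed only for $j=L$, where a carry may add $A_{k,k}=a_{0,k}$. For $j<L$ we have $\epsilon=0$. If in addition $k\ge1$, then $\psi$ depends on $x_j$ only through the summand $\mu_0x_j$.

Now fix $j<L$ and $1\le r\le s$, and put $r':=s-r$. In each block, consider the string that starts with the last $r$ digits of $x_j$. For $k\ge1$, its first $ks$ digits consist of

- the residue $x_j \bmod p^r$,
- the symbols $x_{j+1},\ldots,x_{j+k-1}$, and
- the first $r'$ digits of $x_{j+k}$.

Prescribe the first two items. Then $x_j$ runs through a residue class modulo $p^r$. By (9), and because $\mu_0$ is a unit, so does $x_{j+k}$. Thus every string of $ks$ digits occurs exactly once in the cell. This holds trivially for $k=0$.

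Let $z_t$ be the unique string of the cell whose first $ks$ digits agree with those of $\alpha$. The cell contributes exactly

$$\mathbf 1[z_t<\alpha]-\{q^k\alpha\} \tag{10}$$

to the error. Let $\beta$ be the integer formed by the next $r$ digits of $\alpha$, and $\beta'$ the integer formed by the $r'$ digits after these. Then $\{q^k\alpha\}=\beta/p^r+\beta'/q+O(1/q)$.

By (9), the next $r$ digits of $z_t$ form the residue $(c-a_{j,k}t)\bmod p^r$. The constant $c$ is determined by the data and the first $k$ columns. The number of $t\in\{1,\ldots,N_k\}$ for which this residue is smaller than $\beta$ equals

$$N_k\beta/p^r+F(a_{j,k}),$$

where $F$ is the error of a query of order $r$ with $t_0=0$.

The residue equals $\beta$ for the values $t=t_0+p^ru$, $u\in J$. Here $t_0$ and the interval $J$ are determined by $c$, $\beta$, $N_k$ and $a_{j,k}$. We have $|J|\le p^{r'}$ and $|J|=N_k/p^r+O(1)$.

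For these $t$, all of $x_{j+1},\ldots,x_{j+k}$ are prescribed by $\alpha$. Applying (9) at $j+1$ gives

$$x_{j+k+1}=c'-a_{j+1,k}(t_0-\epsilon+p^ru),$$

where $c'$ and $\epsilon$ are determined by the data and the first $k$ columns. The number of $u\in J$ for which the first $r'$ digits of this symbol form a number below $\beta'$ equals

$$|J|\beta'/p^{r'}+F'(a_{j+1,k}).$$

Here $F'$ is the error of a query of order $r'$, and $F'=0$ if $r'=0$. At most one $u\in J$ gives exactly $\beta'$.

Summing (10) over $t$, we obtain $F(a_{j,k})+F'(a_{j+1,k})+O(1)$. Finally, sum over $j$, $r$ and $k$, and collect the errors evaluated at $a_{j,k}$ into $\Phi_{j,k}$. There are at most two of each order, and they depend only on the quantities listed in the lemma. $\square$

We would like the multipliers to be independent and uniform in $G^*$. This is impossible, since column $k$ has only $L-k$ free entries but determines $L$ multipliers. The next lemma shows that the dependence is hardly visible on any half of them.

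**Lemma 7.** *Let the columns $0,\ldots,k-1$ of an admissible matrix be given. There is a probability distribution on the admissible choices of column $k$ with the following properties.*

(i) *All $a_{j,k}$ lie in $G^*$.*

(ii) *For every cyclic interval $H\subseteq\mathbb Z_L$ with $|H|\le L-4M$, the distribution of $(a_{j,k})_{j\in H}$ has density at most $2$ with respect to the uniform distribution on $(G^*)^H$.*

*Proof.* Write $a_{j,k}=1+pb_j$ with $b_j\in R:=\mathbb Z_{q/p}$. Let $\Gamma:R^L\to R^L$ be the linear map that (7) applies to column $k$, reduced modulo $q/p$. The attainable vectors $b$ form a coset $b^\circ+\mathcal C$. Here $\mathcal C$ is the image under $\Gamma$ of the vectors whose first $k$ entries vanish.

Every vector differs from one of these by a combination of the first $k$ columns, and $\Gamma$ annihilates those columns. Hence $\mathcal C=\Gamma(R^L)$. Solving (7) successively, we can prescribe any $L-k$ cyclically consecutive coordinates of an element of $\mathcal C$. Therefore an element of the annihilator $\mathcal C^\perp$ is determined by any $k$ cyclically consecutive coordinates.

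Choose the $1+pb_j$ independently and uniformly from $G^*$. Let $\hat g(x):=\mathbb E\,e(xb_jp/q)$ for $x\in R$, and let $\delta:=|G\setminus G^*|/|G^*|=O(s^{-3})$. Then $|\hat g(x)|\le\delta$ for $x\ne0$. Parseval's identity gives $\sum_{x\ne0}|\hat g(x)|^2=\delta$. Hence $\sum_x|\hat g(x)|^4\le1+\delta^3$.

The complement of $H$ contains four disjoint cyclic intervals $H_1,\ldots,H_4$ of length $k$. By Fourier inversion and the inequality of arithmetic and geometric means,

$$\begin{aligned}
\Big|\,|\mathcal C^\perp|\Pr\big[b\in b^\circ+\mathcal C\ \big|\ (b_j)_{j\in H}\big]-1\Big|
&\le\sum_{0\ne\zeta\in\mathcal C^\perp}\ \prod_{j\notin H}|\hat g(\zeta_j)|\\
&\le\frac14\sum_{i=1}^4\ \sum_{0\ne\zeta\in\mathcal C^\perp}\ \prod_{j\in H_i}|\hat g(\zeta_j)|^4\\
&\le(1+\delta^3)^k-1.
\end{aligned}$$

This is $O(s^{-2})$, as $k<s^7$. So the event $b\in b^\circ+\mathcal C$ has positive probability, and conditioning on it changes the distribution of $(b_j)_{j\in H}$ by a factor $1+O(s^{-2})$. We take this conditional distribution and choose a column that produces $b$. $\square$

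We now combine Theorem 2 with the two lemmas.

*Proof of Theorem 1.* Choose the columns of $A$ one after the other according to Lemma 7. Fix arbitrary data as in Lemma 6, that is, a number $N<q^M$, a vector $y\in\mathbb Z_q^L$ and $Ms$ digits of $\alpha$. We do not require $y=B(N)$. There are $q^{2M+L}=\exp(O(s^8))$ choices of data.

Let $\lambda=\pm s^{-7}$. For every batch $\Phi$, Theorem 2(i) gives $|\lambda\Phi|\le1$ on $G^*$. Parts (ii) and (iii) then yield, for $a$ uniform in $G^*$,

$$\mathbb E\exp(\lambda\Phi(a))\le1+|\lambda|\,|\mathbb E\,\Phi|+\lambda^2\,\mathbb E\,\Phi^2\le\exp(O(s^{-6})). \tag{11}$$

Split $\mathbb Z_L$ into two cyclic intervals whose lengths differ by at most one. Let $H$ be either of them, and put

$$X_H:=\sum_{k<M}\sum_{j\in H}\Phi_{j,k}(a_{j,k}).$$

Condition on the first $k$ columns, and apply Lemma 7 to $H$ enlarged by its preceding element. At the cost of a factor $2$, we may treat these multipliers as independent and uniform in $G^*$. We reveal them in cyclic order. The batch $\Phi_{j,k}$ is then known before $a_{j,k}$ is revealed, so (11) applies at each step. Doing this for all columns, we get

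$$\mathbb E\exp(\lambda X_H)\le2^M\exp\big(O(LMs^{-6})\big)=\exp(O(s^8)).$$

By Markov's inequality,

$$\Pr\big[|X_H|>Ks^{15}\big]\le\exp\big(O(s^8)-Ks^8\big).$$

For a sufficiently large constant $K$, a union bound gives a matrix $A$ for which $|X_H|\le Ks^{15}$ holds for both halves and all data. In particular, this covers the data with $y=B(N)$. Put $W_s:=W(A)$.

We have $LMs=O(s^{15})$. By Lemma 6, the positions in any initial segment of $W_s$ therefore have discrepancy $O(s^{15})$, whatever digits follow $W_s$. The last block of the segment, complete or not, adds only $O(Ls)$.

Fix a sufficiently large $s_0$, and let $\xi$ have the base $p$ expansion

$$\xi=0.\,W_{s_0}\,W_{2s_0}\,W_{4s_0}\cdots.$$

Each word starts with the zero block. Thus the expansion does not end in a string of digits $p-1$, and lexicographic comparison agrees with the order of real numbers.

Suppose that the $N$-th digit lies in $W_s$ with $s>s_0$. Adding the errors of the words up to $W_s$ gives

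$$D_N(\xi)=O\big(s^{15}+(s/2)^{15}+\cdots\big)=O(s^{15}).$$

On the other hand, $N\ge|W_{s/2}|\ge p^{(s/2)^8}$, so $s^8=O(\log N)$. Hence $D_N(\xi)=O(\log^{15/8}N)$. The finitely many smaller values of $N$ only affect the constant. $\square$

## 5 Conclusion

We showed that in every prime base there is a normal number with discrepancy $O(\log^{15/8}N)$. Hence the order $\log^2N$, which is exact for Levin's numbers, is not the best possible.

The exponent results from a balance between two effects. With $m=Ms$, there are about $(m/s)^2$ batches, each with mean $O(s)$. Their total mean is thus $O(m^2/s)$, which favors large $s$. Their fluctuations are of order $m^{3/2}s^3$, which favors small $s$. We do not claim that the resulting exponent is optimal, and sharper moment bounds in Lemma 4 would lower it.

Two problems remain. Our proof does not cover composite bases. More importantly, the order asked for by Korobov is still only known to lie between $\log N$ and $\log^{15/8}N$. The lower bound is Schmidt's bound for arbitrary sequences, and we know of none that exploits the overlap between consecutive points.
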